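\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\T{\mathbb{T}}
\def\e{\varepsilon}
\def\o{\omega}
\def\pa{\partial}
\def\dd{\mathbf{d}}
\def\cav{\operatorname{cav}}
\def\tr{\operatorname{tr}}

\begin{document}

\title{\bf Convergence Rates of Monotone Schemes for Degenerate Isaacs Equations and Path Dependent PDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an error bound for monotone approximations of fully nonlinear parabolic equations that need be neither convex nor uniformly parabolic, and whose data may depend on the path. For Lipschitz data in dimension $d$ and time step $h$, the error is $O(|\log h|^{-\theta})$ for every $\theta<1/(d+5)$. It is bounded by a power of $h$ when $d=1$. To our knowledge this is the first rate for general degenerate Isaacs equations, even without path dependence. We compare the scheme with the pseudo Markovian approximations of Ekren and Zhang. In place of regularity theory we use a version of the Crandall--Ishii lemma in which the test functions touch on balls of explicit radius.
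\end{abstract}

\section{Introduction}

This paper concerns the numerical approximation of the equation
\begin{equation}\label{PPDE}
\pa_t u+G(t,\o,u,\pa_\o u,\pa^2_{\o\o}u)=0,\qquad u(T,\o)=\xi(\o),
\end{equation}
where $\o$ is a continuous path in $\R^d$. If the data depend only on the current value of the path, this path dependent PDE (PPDE) is an ordinary parabolic PDE. The model case is the Isaacs equation of a zero sum game with controlled volatility. Its generator is in general neither convex nor concave in the Hessian, and it may degenerate.

For PDEs, Barles \& Souganidis \cite{BS} proved that monotone, stable and consistent schemes converge. Their compactness argument gives no rate, and general error bounds have since been found in two situations. For convex or concave equations one can mollify semi-solutions, see Krylov \cite{K1} and Barles \& Jakobsen \cite{BJ}. For uniformly elliptic or parabolic equations one can use regularity theory, see Caffarelli \& Souganidis \cite{CS}, Krylov \cite{K2} and Turanova \cite{Tur}. Obtaining an error bound when both properties fail is a long-standing problem. The second order results we know of treat special structures, such as stationary equations in one dimension (Jakobsen \cite{Jak}) and Bellman equations with an obstacle (Bonnans, Maroso \& Zidani \cite{BMZ}).

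Less is known for PPDEs. Convergence theorems are due to Zhang \& Zhuo \cite{ZZ} and Ren \& Tan \cite{RT}. Rates are available when the solution is smooth \cite{ZZ}, and for particular probabilistic schemes for control problems, see Dolinsky \cite{Dol} and Tan \cite{Tan}.

Our aim is to dispense with convexity, nondegeneracy and the Markov property at the same time. Let the data be Lipschitz continuous for the uniform norm, and let $u_h$ be given by a monotone one-step scheme with consistency order $\kappa$. We show in Theorem \ref{thm-rate} that
\[
|u_h-u|\le C|\log h|^{-\theta}\quad\text{for all }\theta<\frac1{d+5},
\qquad\text{and}\qquad |u_h-u|\le Ch^{\kappa/220}\quad\text{if }d=1 .
\]
No regularity of $u_h$ is assumed. We do not obtain an algebraic rate for $d\ge2$, and we do not know whether one holds in this generality.

The starting point is an idea of Ekren \& Zhang \cite{EZ}, who studied wellposedness of degenerate PPDEs. They freeze the path between successive exit times from small space-time cones, a device motivated by Bayraktar \& Yao \cite{BY}. On a cone, unlike a cylinder, the frozen PDE has a continuous viscosity solution however degenerate it is. These solutions can therefore be glued into a piecewise Markovian process $u^\e$. We use $u^\e$ as the intermediary between the scheme and the equation. We show that a penalized difference of $u_h$ and $u^\e$ cannot be nearly maximal on the side of a cone. This reduces the error estimate to a finite dimensional question inside a single cone.

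That question contains the difficulty already present for PDEs. The Crandall--Ishii lemma \cite{CIL} produces test functions on neighborhoods of unknown size, whereas a scheme can only use test functions on neighborhoods that are large compared with its step. We prove the lemma with an explicit radius. The proof inserts $C^{1,1}$ functions between the regularized semi-solutions, as in Ilmanen's lemma \cite{Ber}. It then finds a scale at which these functions are almost quadratic, by a quantitative differentiation argument of the kind that goes back to Dorronsoro \cite{Dor}. The use of test functions with a definite radius comes from \cite{CS}, where the radius is supplied by uniform ellipticity.

Section 2 collects the assumptions and the results we need from \cite{EZ}. Section 3 contains the quantitative Crandall--Ishii lemma. We compare $u_h$ with $u^\e$ in Section 4 and deduce the rates in Section 5. Section 6 treats Isaacs equations, and the Appendix contains three technical proofs.

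\section{Preliminaries}

\subsection{The canonical setting}

Let $\Omega$ be the space of continuous paths $\o:[0,T]\to\R^d$ with $\o_0=0$, with the uniform norm $\|\cdot\|$, and put
\[
\dd\big((t,\o),(t',\o')\big):=|t-t'|^{1/2}+\|\o_{\cdot\wedge t}-\o'_{\cdot\wedge t'}\|.
\]
For symmetric matrices we write $\gamma:\gamma':=\tr(\gamma\gamma')$ and $|\gamma|^2:=\gamma:\gamma$. The following assumption is in force throughout.

\begin{assum}\label{assum-G}
There is a constant $L\ge1$ such that:

(i) $G(t,\o,y,p,\gamma)$ is $\dd$-continuous in $(t,\o)$, nonincreasing in $y$, nondecreasing in $\gamma$, and $L$-Lipschitz in each of $y,p,\gamma$. Moreover $|G(\cdot,0,0,0)|\le L$.

(ii) $|\xi|\le L$ and $|\xi(\o)-\xi(\o')|\le L\|\o-\o'\|$.

(iii) If $\lambda>0$ and $Xa\cdot a-Yb\cdot b\le\lambda|a-b|^2$ for all $a,b\in\R^d$, then, with $\delta:=\dd((t,\o),(t',\o'))$,
\[
G(t,\o,y,p,X)-G(t',\o',y,p,Y)\le L\big[\lambda\delta^2+(1+|y|+|p|)\delta\big].
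\]
\end{assum}

Condition (iii) is the Lipschitz form of the usual structure condition \cite[(3.14)]{CIL}. It allows controlled, degenerate and path dependent volatility, see Section \ref{sect-Isaacs}.

\subsection{Hitting times and path frozen PDEs}

Fix $\e>0$ and let $L_1:=L+1$. Following \cite{EZ}, define $H_0:=0$ and
\[
H_{i+1}:=\inf\big\{t\ge H_i:\ |\o_t-\o_{H_i}|+L_1(t-H_i)\ge\e\big\}\wedge T .
\]
The corresponding cones are
\[
Q_t:=\big\{(s,x):\ t<s<T,\ |x|+L_1(s-t)<\e\big\}.
\]
Let $\pa Q_t$ be the part of the boundary that lies in $\{s>t\}$, and let $\widehat Q_t:=Q_t\cup\pa Q_t\cup\{(t,0)\}$. Points of $\pa Q_t$ with $s<T$ are called \emph{lateral}.

A \emph{skeleton} is a sequence $\pi=(t_i,x_i)_{1\le i\le k}$, $k\ge0$, in which $(t_i,x_i)$ is a lateral point of $Q_{t_{i-1}}$, with $t_0:=0$. Write $t_\pi:=t_k$ and $x_\pi:=x_1+\dots+x_k$. Let $\o^\pi$ be the path that interpolates the points $(t_i,x_1+\dots+x_i)_{0\le i\le k}$ linearly and is constant after $t_k$. We use the same notation when the last time equals $T$.

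\begin{prop}[Ekren \& Zhang]\label{prop-EZ}
There are continuous functions $v_\pi:\widehat Q_{t_\pi}\to\R$, indexed by the skeletons and bounded by a constant depending only on $L$ and $T$, such that $v_\pi$ is a viscosity solution of
\begin{equation}\label{frozen}
\pa_sv+G(s,\o^\pi,v,Dv,D^2v)=0\quad\text{in }Q_{t_\pi},
\end{equation}
and, for $(s,x)\in\pa Q_{t_\pi}$ and $\pi':=(\pi,(s,x))$,
\begin{equation}\label{compat}
v_\pi(s,x)=v_{\pi'}(s,0)\ \text{ if }s<T,\qquad v_\pi(s,x)=\xi(\o^{\pi'})\ \text{ if }s=T.
\end{equation}
Put $u^\e(t,\o):=v_\pi(t,\o_t-x_\pi)$, where $\pi$ lists the pairs $(H_i,\o_{H_i}-\o_{H_{i-1}})$ with $H_i\le t$ and $H_i<T$. Then $u^\e$ is continuous in $t$. If $u^\e$ converges uniformly as $\e\to0$, its limit is the unique pseudo Markovian viscosity solution of \eqref{PPDE}.
\end{prop}

This combines Lemma 5.4, Remark 3.6 and Theorems 4.1 and 5.5 of \cite{EZ}, in their Crandall--Lions version. The results there assume that \eqref{frozen} is solvable for all bounded continuous boundary data, and we verify this in Subsection \ref{app-solv}. Pseudo Markovian solutions are defined in \cite[Definition 3.7]{EZ}, through approximation from above and below by piecewise Markovian semi-solutions. We use the notion only through Proposition \ref{prop-EZ}.

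\subsection{Monotone schemes}

Let $h\le\frac12$ with $T/h\in\mathbb N$, and let $I_h:=\{0,h,\dots,T\}$. For $t\in I_h\setminus\{T\}$ and $e\in\R^d$, let $\o\otimes_te$ be the path that equals $\o$ on $[0,t]$, moves linearly to $\o_t+e$ on $[t,t+h]$, and then stays constant. A scheme is a recursion
\begin{equation}\label{scheme}
u_h(T,\o)=\xi(\o),\qquad u_h(t,\o)=\T_h^{t,\o}\big[e\mapsto u_h(t+h,\o\otimes_te)\big].
\end{equation}
The real valued operator $\T_h^{t,\o}$ depends on $\o$ only through $\o_{\cdot\wedge t}$. It acts on a class of bounded functions that contains $C^4_b(\R^d)$ and the functions occurring in \eqref{scheme}.

\begin{assum}\label{assum-T}
(i) If $\phi\le\psi$, then $\T_h^{t,\o}[\phi]\le\T_h^{t,\o}[\psi]$.

(ii) There are $\kappa\in(0,1]$ and $L_0$ such that, for all $\phi\in C_b^4(\R^d)$,
\[
\big|\T_h^{t,\o}[\phi]-\phi(0)-hG\big(t,\o,\phi(0),D\phi(0),D^2\phi(0)\big)\big|\le L_0h^{1+\kappa}\big(1+\|\phi\|_{C^4}\big).
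\]
\end{assum}

\begin{eg}\label{eg-ref}
Such a scheme exists for every $G$. Let $c\in[0,L]$, $|b|\le L$ and $0\le a\le LI$. By Assumption \ref{assum-G} (i),
\[
G(t,\o,y,p,\gamma)=\inf_{y',p',\gamma'}\ \sup_{a,b,c}\ \big[\ell-cy+b\cdot p+a:\gamma\big],
\]
where $\ell:=G(t,\o,y',p',\gamma')+cy'-b\cdot p'-a:\gamma'$. Let $W$ be uniform on $\{-1,1\}^d$. By Taylor's formula,
\[
\T_h^{t,\o}[\phi]:=\inf_{y',p',\gamma'}\ \sup_{a,b,c}\ \Big\{h\ell+e^{-ch}\,\E\big[\phi\big(hb+(2ha)^{1/2}W\big)\big]\Big\}
\]
satisfies Assumption \ref{assum-T} with $\kappa=1$ and $L_0=L_0(d,L)$.
\end{eg}

Unless stated otherwise, $C$ denotes a constant depending only on $d,T,L,L_0$, and $\e$ is small in terms of these quantities. We fix a smooth function $\chi:\R^d\to[0,1]$ that vanishes near $0$ and equals $1$ on $\{|x|\ge1\}$. The next lemma is proved in the Appendix.

\begin{lem}\label{lem-terminal}
Let Assumption \ref{assum-T} hold and put $\tau:=\e^8$. There is $C_0=C_0(T,L,L_0)$ such that $|u_h|\le C_0$ and $|v_\pi|\le C_0$. Moreover, for $t,s\ge T-\tau$,
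\[
|u_h(t,\o)-\xi(\o_{\cdot\wedge t})|\le C\e,\qquad |v_\pi(s,x)-\xi(\o^\pi)|\le C\e .
\]
\end{lem}

\section{The Crandall--Ishii lemma at a positive scale}

No equation appears in this section. We work in $\R^n$, $n\ge2$, and the constants $c,C>0$ depend only on $n$.

\begin{defn}
A polynomial $P$ of degree at most two \emph{touches $f$ from above at $z$ with radius $r$} if $P(z)=f(z)$ and $P\ge f$ on $B_r(z)$. Touching from below is defined in the same way.
\end{defn}

\begin{lem}\label{lem-diff}
Let $w:\R^n\to\R^2$ be $C^{1,1}$ with $|D^2w|\le1$. Let $\eta,\varrho\in(0,\frac12]$, and let $E\subset[-\frac12,\frac12]^n$ have measure at least $\varrho$. Then there are $z\in E$, a radius $r$ with
\[
\exp\big(-C\eta^{-2-n/2}|\log\eta|\,|\log\varrho|\big)\le r\le\tfrac18,
\]
and a quadratic map $q$ such that $|w-q|\le\eta r^2$ on $\overline B_r(z)$. The Hessian of $q$ is the average of $D^2w$ over a cube.
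\end{lem}

\begin{proof}
It suffices to treat $\eta\le\frac1{64}$ and to obtain the error $C\eta r^2$. Choose $j$ with $2^{-j}\le\eta^{3/2}<2^{1-j}$. For a dyadic subcube $S$ of $[-\frac12,\frac12]^n$, let $A_S$ be the average of $D^2w$ over $S$. Let $\mathcal D_i(S)$ be the set of descendants of $S$ after $i$ generations, and put
\[
\mathcal E(S):=\sum_{S'\in\mathcal D_j(S)}\frac{|S'|}{|S|}\,|A_{S'}-A_S|^2 .
\]
We call $S$ \emph{flat} if $\mathcal E(S)\le\eta^{2+n/2}$. The \emph{core} of $S$ is the concentric cube of half the side.

{\it Step 1.} Let $z$ lie in the core of a flat cube $S$ of side $\ell$, and put $r:=\ell/8$. Let $\varphi$ be a standard even mollifier of radius $\sigma:=\sqrt\eta\,\ell\le\ell/8$. Let $\bar A$ be the function equal to $A_{S'}$ on each $S'\in\mathcal D_j(S)$. At points of $\overline B_r(z)$, convolution with $\varphi$ involves only values in $S$. There we have
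\[
|\varphi*(D^2w-\bar A)|\le C\,\frac{2^{-j}\ell}{\sigma}\le C\eta,\qquad
|\varphi*(\bar A-A_S)|\le C\Big(\frac\ell\sigma\Big)^{n/2}\mathcal E(S)^{1/2}\le C\eta .
\]
The first bound holds because $D^2w-\bar A$ has mean zero on each $S'$. The second is the Cauchy--Schwarz inequality. Thus $|D^2(\varphi*w)-A_S|\le C\eta$ on $\overline B_r(z)$. Since also $|w-\varphi*w|\le\sigma^2=64\eta r^2$, Taylor's formula gives the required $q$, with $D^2q=A_S$.

{\it Step 2.} Martingale differences are orthogonal, so for every dyadic cube $S_0$,
\[
\sum_{i\ge0}\ \sum_{S\in\mathcal D_{ij}(S_0)}|S|\,\mathcal E(S)\le|S_0|.
\]
Let $N:=\lceil2\eta^{-2-n/2}\rceil$. For some $i<N$ the inner sum is at most $\frac12\eta^{2+n/2}|S_0|$, so the flat cubes of that generation cover at least half of $S_0$. Their cores cover at least the fraction $2^{-n-1}$ of $S_0$, and are unions of cubes from $\mathcal D_{Nj}(S_0)$.

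Start with $S_0=[-\frac12,\frac12]^n$, and repeat the argument in each cube of $\mathcal D_{Nj}(S_0)$ that is not yet covered. After $k$ rounds the uncovered set has measure at most $(1-2^{-n-1})^k$. This is less than $\varrho$ for some $k\le C|\log\varrho|$. Hence $E$ meets the core of a flat cube of side at least $2^{-kNj}$, and Step 1 applies.
\end{proof}

We write $\cav\Phi$ for the concave envelope of $\Phi$. If $\Phi$ has a finite concave majorant and $\Phi+\frac N2|z|^2$ is convex, then
\begin{equation}\label{cav}
\cav\Phi\in C^{1,1}(\R^n)\quad\text{and}\quad-NI\le D^2\cav\Phi\le0 .
\end{equation}
Indeed, $\cav\Phi(z)$ is the supremum of $\sum_i\mu_i\Phi(z+a_i)$ over finite convex combinations with $\sum_i\mu_ia_i=0$, so $\cav\Phi+\frac N2|z|^2$ is convex.

With suitably large constants $C_n$, define
\begin{equation}\label{rn}
r_2(\eta):=\eta^9/C_2,\qquad r_n(\eta):=\exp\big(-C_n\eta^{-2-n/2}|\log\eta|^2\big)\quad\text{for }n\ge3 .
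\end{equation}

\begin{lem}\label{lem-core}
Let $f\le g$ be real functions on $\R^n$ with $f(0)=g(0)$, such that $f+|z|^2$ is convex and $g-|z|^2$ is concave. For every $\eta\in(0,\frac12]$ there is a symmetric matrix $X$, with $-2I\le X\le3I$, such that:

(i) a quadratic with Hessian $X+\eta I$ touches $f$ from above at a point of $B_1$ with radius $r_n(\eta)$;

(ii) a quadratic with Hessian $X-\eta I$ touches $g$ from below at a point of $B_1$ with radius $r_n(\eta)$.
\end{lem}

\begin{proof}
We treat $n\ge3$ here and $n=2$ in Subsection \ref{app-plane}. Put $\nu:=\eta/20$, $\Phi:=f-g-\nu|z|^2$ and $\Gamma:=\cav\Phi$. By \eqref{cav}, $-5I\le D^2\Gamma\le0$.

Let $E$ be the set of points that maximize $\Phi(z)-p\cdot z$ for some $|p|\le\nu/4$. Since $\Phi\le-\nu|z|^2$ and $\Phi(0)=0$, each such maximum is attained, and $E$ is a compact subset of $\overline B_{1/4}$. At a maximizer we have $\Gamma=\Phi$ and $D\Gamma=p$. The $5$-Lipschitz map $D\Gamma$ therefore sends $E$ onto $\overline B_{\nu/4}$, and so $|E|\ge c\nu^n$.

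Next define
\[
w_1:=\cav\big(f-\tfrac32|z|^2\big)+\tfrac32|z|^2,\qquad w_2:=w_1-\Gamma-\nu|z|^2 .
\]
The function $g+\nu|z|^2+\Gamma$ majorizes $f$, equals $f$ on $E$, and becomes concave after subtracting $\frac32|z|^2$. Hence
\[
f\le w_1\quad\text{and}\quad w_2\le g,\quad\text{with equality in both on }E .
\]
By \eqref{cav}, $-2I\le D^2w_1\le3I$, and $D^2w_2$ is bounded with $D^2w_2\ge D^2w_1-2\nu I$.

Apply Lemma \ref{lem-diff} to a small multiple of $(w_1,w_2)$. We obtain $z_0\in E$, a radius $r$ with $2r_n(\eta)\le r\le\frac18$, and quadratics $q_i$ with $|w_i-q_i|\le\nu r^2$ on $\overline B_r(z_0)$. Their Hessians are averages over the same cube. Thus $X:=D^2q_1$ satisfies $-2I\le X\le3I$ and $D^2q_2\ge X-2\nu I$.

On $\overline B_r(z_0)$ we have $f-q_1\le\nu r^2$, while $(f-q_1)(z_0)\ge-\nu r^2$. The maximum of $f-q_1-9\nu|z-z_0|^2$ over this ball is therefore attained in $B_{r/2}(z_0)$. At that point $f$ is touched from above with Hessian $X+18\nu I$ and radius $r/2$. In the same way, $g$ is touched from below with Hessian $D^2q_2-18\nu I\ge X-\eta I$. Raising the first Hessian and lowering the second preserves the touching.
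\end{proof}

\begin{prop}\label{prop-sums}
Let $U,-V:\R^n\to[-\infty,\infty)$ be upper semicontinuous and equal to $-\infty$ outside a bounded set. Suppose that
\[
J(z,z'):=U(z)-V(z')-\tfrac12|z-z'|^2
\]
has a finite maximum $M$, attained at $(z_1^*,z_2^*)$, and put $p:=z_1^*-z_2^*$. For all $\delta,\eta\in(0,\frac12]$ there are points $\hat z_1,\hat z_2$ and quadratics $P_1,P_2$ such that:

(i) $P_1$ touches $U$ from above at $\hat z_1$ and $P_2$ touches $V$ from below at $\hat z_2$, both with radius $c\,\delta(1+|p|)^{-1}r_n(\eta/4)$;

(ii) $J(\hat z_1,\hat z_2)\ge M-\delta$, $|\hat z_1-\hat z_2-p|\le\delta$, and $|DP_i(\hat z_i)-p|\le\delta$ for $i=1,2$;

(iii) $|D^2P_i|\le C$, and for all $a,b\in\R^n$,
\[
D^2P_1\,a\cdot a-D^2P_2\,b\cdot b\le3|a-b|^2+\eta\big(|a|^2+|b|^2\big).
\]
\end{prop}

\begin{proof}
Define
\[
f(z):=\max_{z'}\big[U(z')-|z-z'|^2\big],\qquad g(z):=M+\min_{z'}\big[V(z')+|z-z'|^2\big].
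\]
Then $f\le g$, $f+|z|^2$ is convex and $g-|z|^2$ is concave. Let $z_0:=\frac12(z_1^*+z_2^*)$. Testing with $z'=z_1^*$ and $z'=z_2^*$ gives an affine function $\ell$ with slope $p$ such that
\begin{equation}\label{pinch}
\ell-|z-z_0|^2\le f\le g\le\ell+|z-z_0|^2 .
\end{equation}

Let $\sigma:=c\,\delta/(1+|p|)$ with $c$ small. Apply Lemma \ref{lem-core}, with $\eta/4$, to $\sigma^{-2}f(z_0+\sigma\,\cdot)$ and $\sigma^{-2}g(z_0+\sigma\,\cdot)$. This gives quadratics $q_1,q_2$ with Hessians $X\pm\frac\eta4I$. They touch $f$ from above at $z_1$ and $g$ from below at $z_2$ with radius $\sigma r_n(\eta/4)$, where $z_i\in B_\sigma(z_0)$. By \eqref{pinch} and the convexity properties of $f$ and $g$, we have $|Dq_i(z_i)-p|\le C\sigma$.

Let $\hat z_1$ and $\hat z_2$ be optimal in the definitions of $f(z_1)$ and $g(z_2)$. Then
\[
Dq_1(z_1)=2(\hat z_1-z_1),\qquad Dq_2(z_2)=2(z_2-\hat z_2).
\]
It follows that $|\hat z_i-z_i^*|\le C\sigma$. Using \eqref{pinch} again, $J(\hat z_1,\hat z_2)\ge M-C(1+|p|)\sigma$.

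The matrices $S_1:=(I+X/6)^{-1}$ and $S_2:=(I-X/6)^{-1}$ have operator norm at most $2$. Define
\begin{align*}
P_1(\hat z_1+a)&:=q_1(z_1+S_1a)+|\hat z_1+a-z_1-S_1a|^2,\\
P_2(\hat z_2+b)&:=q_2(z_2+S_2b)-|\hat z_2+b-z_2-S_2b|^2-M .
\end{align*}
Property (i) follows from the definitions of $f$ and $g$. Since $DP_i(\hat z_i)=Dq_i(z_i)$, property (ii) holds when $c$ is small. Finally,
\begin{align*}
D^2P_1\,a\cdot a&\le\min_{k\in\R^n}\big[Xk\cdot k+6|a-k|^2\big]+\eta|a|^2,\\
D^2P_2\,b\cdot b&\ge\max_{k\in\R^n}\big[Xk\cdot k-6|b-k|^2\big]-\eta|b|^2,
\end{align*}
because the extrema are attained at $k=S_1a$ and $k=S_2b$. Taking $k=\frac12(a+b)$ in both lines gives (iii).
\end{proof}

\section{Comparison estimate}

Put $\rho_\e:=\e^{26}\,r_{d+1}(\e^2/4)$.

\begin{thm}\label{thm-comp}
Let Assumptions \ref{assum-G} and \ref{assum-T} hold. If $\e$ is small and $h^\kappa\le\rho_\e^5$, then
\[
|u_h(t,\o)-u^\e(t,\o)|\le C\e\qquad\text{for all }t\in I_h,\ \o\in\Omega .
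\]
\end{thm}

\begin{proof}
The assumptions are preserved when we replace $\xi$, $G$ and $\T_h$ by $-\xi$, $-G(t,\o,-y,-p,-\gamma)$ and $\phi\mapsto-\T_h[-\phi]$. It is therefore enough to bound $u_h-u^\e$ from above. The case $t=T$ follows from \eqref{compat}. Fix $(\bar t,\bar\o)$ with $\bar t\in I_h\setminus\{T\}$, and let $\bar\pi$ be the skeleton that defines $u^\e(\bar t,\bar\o)$. Set
\begin{equation}\label{const}
\tau:=\e^8,\qquad A:=9L,\qquad K:=\frac LA\big[486A+9(1+C_0+4A)\big],\qquad\mu(t):=e^{K(t-T)} .
\end{equation}

{\it Step 1. The penalized difference.} We call a skeleton \emph{admissible} if it is obtained from $\bar\pi$ by appending finitely many nodes, possibly none, whose times are at least $\bar t$ and more than $2\tau$ apart from each other. For such $\pi$ and $r\ge\bar t$, define the delayed step path
\[
a^\pi_r:=x_{\bar\pi}+\sum\big\{x_i:\ (t_i,x_i)\text{ is an appended node with }t_i<r-\tau\big\}.
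\]
On $\widehat Q_{t_\pi}$ define
\[
b_\pi(s,x):=\e\big(|x|^2+s-t_\pi\big)+{\bf1}_{\{\pi\ne\bar\pi\}}\,\e^{-3}e^{-(s-t_\pi)/\tau}\big(|x|^2+\e^7\big).
\]
Since $\e^7/\tau=1/\e$, the time derivative of the second term dominates its space derivatives. Hence
\begin{equation}\label{b}
\pa_sb_\pi+L|Db_\pi|+L|D^2b_\pi|\le C\e .
\end{equation}

A \emph{configuration} $(t,\o,\pi,s,x',m)$ consists of an admissible $\pi$, a point $(s,x')\in\widehat Q_{t_\pi}$ with $s\ge\bar t$, a number $m\ge\e$, a time $t\in I_h$ with $t\ge\bar t$, and a path $\o$ such that
\begin{equation}\label{tube}
\o=\bar\o\ \text{ on }[0,\bar t],\qquad|\o_r-a^\pi_r|\le5m\ \text{ for }r\in[\bar t,t].
\end{equation}
Writing $x:=\o_t-x_\pi$, we assign to it the value
\[
\Psi:=\mu(t)u_h(t,\o)-\mu(s)v_\pi(s,x')-b_\pi(s,x')-A\Big(m+\frac{|x-x'|^2}m\Big)-\frac{(t-s)^2}{2\tau^3}.
\]
The expression $m+|x-x'|^2/m$ is a smooth substitute for the uniform distance, in the spirit of the gauge function of Zhou \cite{Zhou}.

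Let $\Psi^*\le2C_0$ be the supremum of $\Psi$. The configuration $(\bar t,\bar\o,\bar\pi,\bar t,\bar\o_{\bar t}-x_{\bar\pi},\e)$ shows that
\[
\mu(\bar t)\,(u_h-u^\e)(\bar t,\bar\o)\le\Psi^*+C\e .
\]
It remains to prove $\Psi^*\le C\e$, and we may assume $\Psi^*\ge\e$.

{\it Step 2. Nearly maximal configurations.} Consider any configuration with $\Psi>\Psi^*-\e^4$. We claim that
\begin{equation}\label{near}
m\le C,\qquad|t-s|\le\tau,\qquad|x-x'|\le2m,\qquad\dd\big((t,\o),(s,\o^\pi)\big)\le9m .
\end{equation}
Since $\Psi>0$, each penalty is at most $2C_0$, which gives the first two bounds. If $|x-x'|>2m$, then replacing $m$ by $2m$ preserves \eqref{tube} and increases $\Psi$ by at least $Am\ge\e$. This is impossible, so the third bound holds.

For the last bound, the spacing of the appended nodes gives $|a^\pi_r-\o^\pi_r|\le2\e$ for all $r\ge\bar t$. Since $t-\tau\ge t_\pi-2\tau$, only the last node can be missing from $a^\pi_r$ when $r\ge t$. Thus
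\begin{equation}\label{last}
|a^\pi_r-x_\pi|\le\e\quad\text{and}\quad|a^\pi_r-a^\pi_t|\le\e\qquad\text{for }r\ge t .
\end{equation}
On $[0,\bar t]$ we have $|\bar\o-\o^\pi|\le2\e$ by the definition of the hitting times. Together with \eqref{tube}, these facts give $\|\o_{\cdot\wedge t}-\o^\pi\|\le5m+3\e$. This proves \eqref{near}.

Next, $(s,x')$ is not a lateral point. Suppose that it is. If $\pi\ne\bar\pi$ and $s-t_\pi\le2\tau$, then $|x'|\ge\e/2$ and $b_\pi(s,x')\ge e^{-2}/(4\e)>2C_0$, which is impossible. So $\pi':=(\pi,(s,x'))$ is admissible. Since $s\ge t-\tau$, we have $a^{\pi'}=a^\pi$ on $[\bar t,t]$, and $(t,\o,\pi',s,0,m)$ is a configuration. By \eqref{compat}, its value exceeds the original value by
\[
b_\pi(s,x')-b_{\pi'}(s,0)\ge\e\big(|x'|^2+s-t_\pi\big)-\e^4\ge\tfrac14\e^3-\e^4>\e^4 .
\]
This contradicts the definition of $\Psi^*$.

Finally, suppose $t=T$ or $s=T$. Then Lemma \ref{lem-terminal} and \eqref{near} give $\Psi\le9Lm+C\e-Am=C\e$, and the proof is complete. We may therefore assume that every configuration with $\Psi>\Psi^*-\e^4$ has $t<T$ and $s<T$.

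{\it Step 3. Reduction to one cone.} Choose a configuration with $\Psi>\Psi^*-\e^5$. Since $v_\pi$ is continuous at $(t_\pi,0)$, we may assume that its time $s=:s_*$ exceeds $t_\pi$. Keep its $\pi$ and $m$ fixed from now on.

For $t\in I_h\cap[\bar t,T]$ and $|x|\le4m$, take the supremum of $\mu(t)u_h(t,\o)$ over all $\o$ that satisfy \eqref{tube} and $\o_t-x_\pi=x$. Extend this function by $-\infty$, and let $U$ be its upper semicontinuous envelope. Let $V:=\mu v_\pi+b_\pi$ on the compact set $\widehat Q_{t_\pi}\cap\{s\ge s_*\}$, and $V:=+\infty$ elsewhere.

Put $\lambda:=2A/m\le2A/\e$. We apply Proposition \ref{prop-sums} in the variables $z=(\e^{-12}t,\sqrt\lambda\,x)\in\R^{d+1}$, with $\eta=\e^2$ and $\delta=\e^{13}$. The maximum $M$ exceeds $\Psi^*-\e^5+Am>0$, so $|p|\le C$.

Returning to the original variables, we obtain quadratics $P_1,P_2$ that touch $U$ from above at a point $(t,x)$ and $V$ from below at a point $(s,x')$, with radius $3\rho_\e$. On these balls, $P_1,P_2$ and their derivatives are bounded by $C\e^{-24}$. At the touching points,
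\begin{equation}\label{first}
|\pa_tP_1-\pa_sP_2|\le2\e,\qquad|DP_i-\lambda(x-x')|\le C\e,\quad i=1,2,
\end{equation}
where $D$ is now the spatial gradient. The spatial Hessians $X$ of $P_1$ and $Y$ of $P_2$ satisfy $|X|+|Y|\le C/\e$ and
\begin{equation}\label{second}
Xa\cdot a-Yb\cdot b\le3\lambda|a-b|^2+2A\e\big(|a|^2+|b|^2\big).
\end{equation}

By the definition of $U$, there are paths $\o^k$ satisfying \eqref{tube} with $x^k:=\o^k_t-x_\pi\to x$ and $\mu(t)u_h(t,\o^k)\to U(t,x)$. For large $k$, the configuration $(t,\o^k,\pi,s,x',m)$ has value greater than $\Psi^*-\e^4$. By Step 2 it satisfies \eqref{near} and \eqref{last}, and we have $t<T$ and $(s,x')\in Q_{t_\pi}$. With $y_1:=U(t,x)$ and $y_2:=\mu(s)v_\pi(s,x')$, we also have
\begin{equation}\label{gap}
y_1-y_2\ge Am+\Psi^*-\e^4>0 .
\end{equation}

{\it Step 4. The two inequalities.} Write $G_\mu(\cdot,y,p,\gamma):=\mu\,G(\cdot,y/\mu,p/\mu,\gamma/\mu)$ for $0<\mu\le1$, and $\widetilde P:=P_1/\mu(\cdot)$.

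Let $|e|\le\rho_\e$. By \eqref{near} and \eqref{last}, $|x^k+e|\le4m$ and the path $\o^k\otimes_te$ satisfies \eqref{tube} up to time $t+h$. Since $h\le\rho_\e$, the touching property gives $u_h(t+h,\o^k\otimes_te)\le\widetilde P(t+h,x^k+e)$ for large $k$. Hence
\[
\phi(e):=\big(1-\chi(e/\rho_\e)\big)\,\widetilde P(t+h,x^k+e)+\chi(e/\rho_\e)\,C_0
\]
majorizes $u_h(t+h,\o^k\otimes_te)$ for all $e\in\R^d$, and $\|\phi\|_{C^4}\le C\e^{-24}\rho_\e^{-4}$. By Assumption \ref{assum-T} and $h^\kappa\le\rho_\e^5$,
\[
u_h(t,\o^k)\le\widetilde P(t+h,x^k)+hG\big(t,\o^k,(\widetilde P,D\widetilde P,D^2\widetilde P)(t+h,x^k)\big)+h\e .
\]
The left side tends to $\widetilde P(t,x)$. Expand in $h$, using $h\e^{-24}\le\e$, and take $\o:=\o^k$ with $k$ large. We obtain
\begin{equation}\label{sub}
\pa_tP_1-Ky_1+G_{\mu(t)}(t,\o,y_1,DP_1,X)\ge-C\e .
\end{equation}

On the other side, $v_\pi-(P_2-b_\pi)/\mu$ has a local minimum, equal to zero, at $(s,x')$ relative to the times $r\ge s$. The supersolution inequality holds at such a one-sided minimum: make the minimum strict, add $\varsigma/(r-s)$, and let $\varsigma\downarrow0$. With \eqref{frozen} and \eqref{b}, this gives
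\begin{equation}\label{super}
\pa_sP_2-Ky_2+G_{\mu(s)}(s,\o^\pi,y_2,DP_2,Y)\le C\e .
\end{equation}

{\it Step 5. Conclusion.} Replacing $\mu(s)$ by $\mu(t)$ in the subscript in \eqref{super} costs at most $C\tau/\e$. By \eqref{first}, replacing both gradients by $\lambda(x-x')$ costs at most $C\e$, and $|\lambda(x-x')|\le4A$. By \eqref{gap} and monotonicity, we may replace $y_1$ by $y_2$ inside $G_{\mu(t)}$ in \eqref{sub}.

Since $\mu(t)\le1$, the function $G_{\mu(t)}$ satisfies Assumption \ref{assum-G} (iii) with the same $L$. By \eqref{second}, that condition applies to $X-2A\e I$ and $Y+2A\e I$, with $3\lambda$ in place of $\lambda$. Subtracting \eqref{super} from \eqref{sub} and using \eqref{near}, we find
\[
K(y_1-y_2)\le L\big[3\lambda(9m)^2+(1+C_0+4A)\,9m\big]+C\e=KAm+C\e,
\]
where the equality is \eqref{const}. Now \eqref{gap} gives $\Psi^*\le C\e$.
\end{proof}

\section{Rate of convergence}

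\begin{thm}\label{thm-rate}
Under Assumption \ref{assum-G}, the PPDE \eqref{PPDE} has a unique pseudo Markovian viscosity solution $u$. For every scheme satisfying Assumption \ref{assum-T} and every $0<\theta<1/(d+5)$,
\begin{equation}\label{rate}
\sup_{t\in I_h,\ \o\in\Omega}|u_h(t,\o)-u(t,\o)|\le
\begin{cases}
C\,h^{\kappa/220},&d=1,\\[2pt]
C\,|\log h|^{-\theta},&d\ge2 .
\end{cases}
\end{equation}
Here $C$ depends only on $d,T,L,L_0,\kappa$ and $\theta$.
\end{thm}

\begin{proof}
Let $\e,\e'$ be small and let $t/T$ be rational. Apply Theorem \ref{thm-comp} to the scheme of Example \ref{eg-ref}, with $t\in I_h$ and $h$ small enough for both $\e$ and $\e'$. This gives $|u^\e-u^{\e'}|(t,\o)\le C(\e+\e')$. By continuity in time the bound holds for all $t$. Hence $u^\e$ converges uniformly. By Proposition \ref{prop-EZ} its limit $u$ is the unique pseudo Markovian viscosity solution, and $|u^\e-u|\le C\e$.

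For a general scheme, Theorem \ref{thm-comp} now gives $|u_h-u|\le C\e$ whenever $\e$ is small and $h^\kappa\le\rho_\e^5$. If $d=1$, then $\rho_\e$ is a constant multiple of $\e^{44}$, and we take $\e=Ch^{\kappa/220}$. If $d\ge2$, then \eqref{rn} gives
\[
|\log\rho_\e|\le C\e^{-(d+5)}|\log\e|^2,
\]
so $\e=|\log h|^{-\theta}$ is allowed for small $h$. For the remaining values of $h$, \eqref{rate} holds because $u_h$ and $u$ are bounded.
\end{proof}

\begin{rem}
(i) The cones enter through the identity \eqref{compat}, which holds at every lateral point and is used in Step 2. On cylinders, a degenerate frozen PDE need not attain its boundary data continuously, see \cite[Example 2.5]{EZ}.

(ii) Every loss in the proof is polynomial in $\e$, except for the radius in Lemma \ref{lem-core}. If that lemma holds in $\R^{d+1}$ with a power of $\eta$ as radius, the same proof gives an algebraic rate in dimension $d$. We can prove this only for $d=1$. We have not optimized the exponents in \eqref{rate}.
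\end{rem}

\section{Isaacs equations}\label{sect-Isaacs}

Let $\mathbb U$ and $\mathbb V$ be arbitrary nonempty sets, and consider
\begin{equation}\label{Isaacs}
G(t,\o,y,p,\gamma):=\inf_{\beta\in\mathbb V}\ \sup_{\alpha\in\mathbb U}\ \Big[\tfrac12\sigma\sigma^\top:\gamma+b\cdot p-cy+f\Big](t,\o,\alpha,\beta).
\end{equation}

\begin{assum}\label{assum-game}
The coefficients $\sigma,b,c,f$ are bounded and $\dd$-Lipschitz in $(t,\o)$, uniformly in $(\alpha,\beta)$, and $c\ge0$. The function $\xi$ is bounded and Lipschitz.
\end{assum}

This implies Assumption \ref{assum-G}. For part (iii), apply the inequality for $X,Y$ to corresponding columns of two matrices $\sigma,\sigma'$. Summing gives $\sigma\sigma^\top:X-\sigma'\sigma'^\top:Y\le\lambda|\sigma-\sigma'|^2$.

\begin{eg}\label{eg-schemes}
The following schemes satisfy Assumption \ref{assum-T} with $\kappa=\frac12$, by Taylor's formula.

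(i) {\it Discrete time games.} Let $W$ be a finitely valued centered random vector with identity covariance, and put
\begin{equation}\label{game}
\T_h^{t,\o}[\phi]:=\inf_\beta\sup_\alpha\Big\{hf+e^{-ch}\,\E\big[\phi(hb+\sqrt h\,\sigma W)\big]\Big\}.
\end{equation}

(ii) {\it Finite differences.} Suppose $\frac12\sigma\sigma^\top=\sum_ja_j\ell_j\ell_j^\top$ for finitely many fixed $\ell_j\in\mathbb Z^d$ and bounded functions $a_j\ge0$. Take the explicit scheme with centered second differences along the $\ell_j$ and upwind first differences. With mesh size $N\sqrt h$ and $N$ large, it is monotone for small $h$. No regularity of the $a_j$ is needed.
\end{eg}

\begin{cor}
Under Assumption \ref{assum-game}, the schemes of Example \ref{eg-schemes} satisfy \eqref{rate}. If the infimum and the supremum in \eqref{Isaacs} commute, then the upper and lower values of the discrete game \eqref{game} differ by at most twice the right side of \eqref{rate}.
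\end{cor}

\begin{proof}
Apply Theorem \ref{thm-rate}. In the second statement, both orders of play in \eqref{game} give schemes consistent with the same $G$.
\end{proof}

When $b=0$, $c=0$ and $\sigma$ is a square matrix, \cite[Theorem 7.3]{EZ} identifies $u$ with the value function of the continuous time game. We end with the classical Markovian problem.

\begin{cor}
Let $\sigma,b,c,f$ be bounded functions of $(t,x,\alpha,\beta)$, uniformly Lipschitz in $x$ and $\frac12$-H\"older in $t$, with $c\ge0$. Let $g$ be bounded and Lipschitz, and let $v$ be the bounded viscosity solution of
\[
\pa_tv+\inf_\beta\sup_\alpha\Big[\tfrac12\sigma\sigma^\top:D^2v+b\cdot Dv-cv+f\Big]=0,\qquad v(T,\cdot)=g .
\]
Let $v_h(T,\cdot)=g$ and $v_h(t,x)=\T_h^{t,x}[v_h(t+h,x+\cdot)]$, where the operators satisfy Assumption \ref{assum-T} for this equation. Then $\sup_{I_h\times\R^d}|v_h-v|$ is bounded by the right side of \eqref{rate}.
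\end{cor}

\begin{proof}
Fix $x$, and evaluate the coefficients at $x+\o_t$ and $g$ at $x+\o_T$. The resulting data satisfy Assumption \ref{assum-game} with constants independent of $x$. Let $w_k$ be the solution of the scheme \eqref{game} with step $h/k$. Applying Theorem \ref{thm-rate} to both schemes bounds $|v_h-w_k|$ on $I_h\times\R^d$ by the right side of \eqref{rate}, uniformly in $k$. By the convergence theorem of \cite{BS}, $w_k\to v$ as $k\to\infty$. The stability and the terminal condition required there are given by Lemma \ref{lem-terminal}.
\end{proof}

\section{Appendix}

\subsection{Solvability of the path frozen PDE}\label{app-solv}

We verify \cite[Assumption 5.3]{EZ}: for every bounded continuous $g$ on $\pa Q_{t_\pi}$, equation \eqref{frozen} has a bounded solution that is continuous on $\widehat Q_{t_\pi}$ and equals $g$ on $\pa Q_{t_\pi}$.

The operator does not depend on $x$, so the comparison principle holds \cite{CIL}. The function $\varrho(s,x):=\e-|x|-L_1(s-t_\pi)$ is concave and vanishes on the lateral boundary. It satisfies $\pa_s\varrho+L|D\varrho|=-1$ for $x\ne0$, and no smooth function touches it from below where $x=0$. Hence, for smooth $\phi$ and large $N$, the functions $\phi\pm N\min(\varrho,T-s)$ are a supersolution and a subsolution with boundary values $\phi$. Perron's method \cite{CIL} gives a continuous solution for smooth data. By uniform approximation we get one for the data $g$ on each set $\{s>t_\pi+\delta\}$. By comparison, these solutions are uniformly bounded and fit together into one solution $v$.

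It remains to show that $v$ has a limit at $(t_\pi,0)$. Prolong the cone backward in time, using the generator $G(s\vee t_\pi,\o^\pi,\cdot)$. Let $v^\delta$ be the solution there for continuous data that are bounded by $\sup|g|$ and equal $g$ for $s\ge t_\pi+\delta$. For small $\delta$, comparison gives
\[
|v-v^\delta|\le N_1e^{-(s-t_\pi)/\delta}\big(|x|^2+N_2\delta\big),
\]
with $N_1,N_2$ independent of $\delta$. Since $v^\delta$ is continuous at $(t_\pi,0)$, the oscillation of $v$ at that point is at most $2N_1N_2\delta$. Let $\delta\to0$. \qed

\subsection{Proof of Lemma \ref{lem-terminal}}

Assumption \ref{assum-T}, applied to constant functions, gives
\[
1+\sup|u_h(t,\cdot)|\le\big(1+(L+L_0)h\big)\big(1+\sup|u_h(t+h,\cdot)|\big).
\]
This bounds $u_h$. The bound on $v_\pi$ is part of Proposition \ref{prop-EZ}.

Fix $(t,\o)$ with $t\ge T-\tau$. Consider grid times $t'\ge t$ and paths $\o'$ that agree with $\o$ on $[0,t]$ and satisfy $|\o'_r-\o_t|\le\e$ on $[t,t']$. We claim that, for a large constant $C_1$,
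\[
u_h(t',\o')\le\xi(\o_{\cdot\wedge t})+L\e+2C_0\,\chi\Big(\frac{\o'_{t'}-\o_t}\e\Big)+C_1\e^{-4}(T-t').
\]
This is clear for $t'=T$. Suppose it holds at $t'+h$, and let $\phi(e)$ be the right side evaluated at $(t'+h,\o'\otimes_{t'}e)$. Then $\phi(e)\ge u_h(t'+h,\o'\otimes_{t'}e)$ for all $e$, because $\phi(e)\ge C_0$ when the new endpoint leaves the ball. Assumption \ref{assum-T} gives
\[
u_h(t',\o')\le\phi(0)+Ch\big(\e^{-4}+C_1\e^4\big),
\]
which closes the induction. Taking $t'=t$ gives the upper bound for $u_h$, and the lower bound is symmetric.

For $v_\pi$, suppose first that $t_\pi\ge T-\tau$. Then $|x|\ge\e/2$ at lateral points. Comparison with
\[
\xi(\o^\pi)\pm\big[L\e+8C_0\e^{-2}|x|^2+C\e^{-2}(T-s)\big]
\]
gives $|v_\pi(t_\pi,0)-\xi(\o^\pi)|\le C\e$. For general $\pi$, this bound and \eqref{compat} show that $|v_\pi-\xi(\o^\pi)|\le C\e$ on $\pa Q_{t_\pi}\cap\{s\ge T-\tau\}$. Comparison with $\xi(\o^\pi)\pm C(\e+T-s)$ completes the proof. \qed

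\subsection{Proof of Lemma \ref{lem-core} in the plane}\label{app-plane}

The argument follows the pattern of \cite{CS}, applied to an auxiliary equation built from $f$ and $g$. It uses Bernstein's classical $L^2$ estimate in the plane, whose constant is polynomial in the ellipticity. All constants here are absolute.

After subtracting an affine function, we have $-|z|^2\le f\le g\le|z|^2$. Put $\nu:=\eta/24$ and $r:=c\nu^9$ with $c$ small. Let $\mathcal X$ be the set of Hessians of quadratics that touch $f$ from above at a point of $B_1$ with radius $r$. Define $\mathcal Y$ in the same way for $g$, with touching from below. Then $2I\in\mathcal X$, every $X\in\mathcal X$ satisfies $X\ge-2I$, and every $Y\in\mathcal Y$ satisfies $Y\le2I$. If $X\le Y+\eta I$ for some such pair, the lemma holds with this $X$. We assume that there is no such pair and derive a contradiction.

{\it Step 1. An auxiliary equation.} Define $F(N):=\sup_{X\in\mathcal X}\lambda_{\min}(N-X)$. It is nondecreasing, and it satisfies $F(N+tI)=F(N)+t$ and $|F(0)|\le2$. Moreover,
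\begin{equation}\label{sep}
F\ge0\ \text{ on }\mathcal X,\qquad F\le-\eta\ \text{ on }\mathcal Y .
\end{equation}
Let $\widetilde F$ be a mollification with $|\widetilde F-F|\le\nu$. Its gradient is a nonnegative matrix of trace one. Mollifying $\cav(f-|z|^2)+|z|^2$ and using \eqref{cav}, we find a smooth $w_0$ with $f-\frac\nu4\le w_0\le g+\frac\nu4$ and $\|w_0\|_{C^2(B_1)}\le C$.

In the plane, smooth uniformly elliptic equations of the form below have classical solutions, without any convexity assumption \cite[Section 17.3]{GT}. Let $w\in C^2(\overline B_1)\cap C^\infty(B_1)$ solve
\begin{equation}\label{aux}
\widetilde F(D^2w)+\nu\Delta w=-\eta/2\ \text{ in }B_1,\qquad w=w_0\ \text{ on }\pa B_1 .
\end{equation}
The barriers $w_0\pm C(1-|z|^2)$ give $|w-w_0|\le C(1-|z|)$. Each $\pa_kw$ solves a linear equation $a:D^2\pa_kw=0$ with $\nu I\le a\le2I$, so $|Dw|\le C$ by the maximum principle. Also $|\bar a:D^2w|\le C$ for a matrix field $\bar a$ with the same bounds as $a$.

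For symmetric $2\times2$ matrices we have $(a:N)^2=\tr(aNaN)+2\det a\,\det N$. Hence
\[
\tfrac14\nu^2|N|^2\le\nu^{-2}(a:N)^2-2\det N .
\]
Since $2\det D^2\psi=\operatorname{div}(\operatorname{cof}D^2\psi\;D\psi)$, integration by parts gives, for every smooth $\psi$ and cutoff $\zeta$,
\[
\int\zeta^2|D^2\psi|^2\le C\nu^{-4}\int\big[\zeta^2(a:D^2\psi)^2+|D\zeta|^2|D\psi|^2\big].
\]
Apply this first to $w$, with $\bar a$, and then to $\pa_kw$. For each fixed $c_1\in(0,1)$ we obtain
\begin{equation}\label{W32}
\int_{B_{1-c_1\nu/2}}|D^3w|^2\le C(c_1)\,\nu^{-12}.
\end{equation}

{\it Step 2. The case $w(0)\le0$.} Let $\Phi:=f-w+\nu(1-|z|^2)$. Then $\Phi(0)\ge\nu$ and $\Phi\le\frac\nu4+C(1-|z|)$. Let $E$ be the set of points that maximize $\Phi(z)-p\cdot z$ over $\overline B_1$ for some $|p|\le\nu/4$. On $E$ we have $\Phi\ge\frac34\nu$, so $E\subset B_{1-c_1\nu}$ for an absolute constant $c_1$.

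At a point of $E$, the function $w+\nu|z|^2$ plus an affine function touches $f$ from above, so $D^2w\ge-3I$ there. Then \eqref{aux} gives $|D^2w|\le C/\nu$, and therefore $0\le-D^2\Phi\le(C/\nu)I$ almost everywhere on $E$. The area formula for the gradient of the semiconvex function $\Phi$ on its contact set gives
\[
|B_{\nu/4}|\le\int_E\det(-D^2\Phi),\qquad\text{so}\qquad|E|\ge\nu^4/C .
\]

By \eqref{W32} and the Hardy--Littlewood maximal inequality, there is $z_1\in E$ such that the average of $|D^3w|^2$ over $B_\sigma(z_1)$ is at most $C\nu^{-16}$ for all $\sigma\le c_1\nu/2$. By the Sobolev--Poincar\'e inequality, $w$ is within $C\nu^{-8}\sigma^3$ of a quadratic on each of these balls. Summing over dyadic radii, $w$ differs from its second order Taylor polynomial at $z_1$ by at most $C\nu^{-8}|z-z_1|^3$. On $B_r(z_1)$ this is at most $\nu|z-z_1|^2$.

It follows that $D^2w(z_1)+4\nu I\in\mathcal X$. But \eqref{aux} and $\Delta w(z_1)\ge-6$ give
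\[
F\big(D^2w(z_1)+4\nu I\big)\le-\frac\eta2+6\nu+5\nu<0,
\]
which contradicts \eqref{sep}.

{\it Step 3. The case $w(0)\ge0$.} The same argument, applied to $\Phi:=w-g+\nu(1-|z|^2)$, gives a point $z_2$ with $D^2w(z_2)\le3I$ and $D^2w(z_2)-4\nu I\in\mathcal Y$. Then
\[
F\big(D^2w(z_2)-4\nu I\big)\ge-\frac\eta2-11\nu>-\eta,
\]
which again contradicts \eqref{sep}. \qed

\end{document}
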